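\documentclass[oneside]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[a4paper]{geometry}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\calv}{\mathcal V}
\newcommand{\calO}{\mathcal O}
\newcommand{\calA}{\mathcal A}
\newcommand{\calR}{\mathcal R}
\newcommand{\cell}{\check{\ell}}
\newcommand{\dd}{\mathrm d}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tE}{\widetilde E}
\newcommand{\tU}{\widetilde U}
\newcommand{\ct}{\chi_{top}}

\title{On the rigidity of rational cuspidal plane curves}
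\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\keywords{Rational cuspidal curves, rigidity conjecture, $\Q$-homology planes,
plumbing graphs, Lipman cone, logarithmic forms}
\subjclass[2020]{Primary 14H50; Secondary 14D15, 14R05, 32S25}

\begin{abstract}
A \emph{rational cuspidal curve} is a complex projective plane curve homeomorphic to the sphere.
In the 1990s Flenner and Zaidenberg conjectured that such a curve is projectively rigid whenever
its complement is of log general type, for instance whenever it has at least three cusps.

We prove this in its infinitesimal form: the minimal embedded resolution $(X,E)$ satisfies
$H^1(X,T_X(-\log E))=0$. In particular, in each degree there are only finitely many such curves up
to projective equivalence. The proof divides the resolution graph according to the signs of the
coefficients of the cycle $Z_K-E$. We do not prove the companion conjecture on unobstructedness,
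but we show that it is equivalent to the numerical identity $K_X\cdot(K_X+E)=0$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
An irreducible curve $C\subset\PP^2$ is called rational cuspidal if it is rational and all its
singularities are locally irreducible. The classification of these curves is an old open problem,
which has been approached from two sides. The complement $U=\PP^2\setminus C$ has the rational
homology of a point, so the theory of open surfaces applies to it. In this way Koras and Palka
proved the Coolidge--Nagata conjecture and showed that $C$ has at most four cusps \cite{KP1,KP2}.
On the other side, $C$ is the projectivized tangent cone of a superisolated surface singularity
whose link is a rational homology sphere. This relates the cusps to Seiberg--Witten invariants,
Heegaard Floer homology and lattice cohomology, see \cite{FLMN,BL,BN}.

If $U$ is not of log general type, then $C$ may have moduli; the graphs of polynomials of degree
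$d\geq5$ are the simplest examples. By Wakabayashi \cite{Wak}, $U$ is of log general type as soon as
$C$ has three cusps. In the log general type case Flenner and Zaidenberg \cite{FZ1,FZ2} conjectured
that $C$ is \emph{projectively rigid} and \emph{unobstructed}. They formulated this more generally
for $\Q$-homology planes of log general type.

To our knowledge, rigidity has been established only for classes of curves which could first be
classified. These are the curves of degree $d$ with at least three cusps and a point of multiplicity
$d-2$ or $d-3$ \cite{FZ2,FZ3}, or of multiplicity $d-4$ under a numerical hypothesis \cite{Fe}, and,
most generally, the curves which satisfy Palka's Negativity Conjecture \cite{Pal}. The latter were
classified by Palka and Pe\l ka \cite{PP1,PP2}. The aim of this note is to prove rigidity with no
additional hypothesis.

\subsection{}
To state the result we fix some notation. Let $\pi:X\to\PP^2$ be the minimal embedded resolution of
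$C$, let $E$ be the reduced total transform of $C$, and put $K=K_X$. Let $\Theta=T_X(-\log E)$ be the
sheaf of vector fields tangent to $E$. The space $H^1(X,\Theta)$ parametrizes the first order
equisingular deformations of $C$ modulo projective transformations, and $H^2(X,\Theta)$ contains the
obstructions. Projective rigidity and unobstructedness mean the vanishing of the first and of the
second space, respectively. Together they imply $K\cdot(K+E)=0$, an identity known as the Weak
Rigidity Conjecture.

Our main result is Theorem \ref{thm:main}:
\begin{center}
\emph{if $\PP^2\setminus C$ is of log general type, then $H^1(X,\Theta)=0$.}
\end{center}
Hence each degree contains only finitely many such curves up to projective equivalence.
Unobstructedness remains open, but it is now equivalent to the Weak Rigidity Conjecture
(Corollary \ref{cor:main}). Other $\Q$-homology planes are not treated here.

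\subsection{}
The method has a parallel in L\'aszl\'o's study \cite{L} of the canonical polynomial of an elliptic
singularity. There an exponent is written as $Z_K-E-\cell$, where $Z_K$ is the anticanonical cycle
and the dual exponent $\cell$ is an anti-nef cycle congruent to $Z_K$. The key step is to divide the
graph according to the signs of the coefficients of the exponent. The anti-nef property then forces
the two parts to have a very special shape.

Our graph is not negative definite, so the theorems of \cite{L} do not apply to it, but a similar step
does. The dimension of $H^1(X,\Theta)$ is the index of the exterior derivative between two finite
dimensional spaces of multivalued forms. The vanishing orders of a form in the kernel give a cycle
$\cell$ which is congruent to $Z_K$ and is anti-nef outside a set of nodes. These nodes lie in the
negative part of $Z_K-E$, while the existence of $\cell$ forces the positive part of $Z_K-E$ to be
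small (Theorem \ref{thm:shape}). Because it is small, we can produce elements of the cokernel by
prescribing residues at these nodes. We then show that there are enough such nodes for the cokernel
to be at least as large as the kernel.

Several tools are borrowed. Logarithmic de Rham complexes on cyclic covers are treated by
Esnault and Viehweg \cite{EV}. Wahl \cite{W1} used the de Rham complex to study logarithmic vector
fields on resolutions of Gorenstein singularities. His conjecture \cite{W2} on the non-Gorenstein case
is a local relative of our problem; it was recently proved for rational and for $\Q$-Gorenstein
singularities in \cite{BPSS,PS}. The Chern class count of Section \ref{s:shape} is a standard device
for foliations, cf.\ \cite{Br}, and the products of $1$-forms in Section \ref{s:main} are used as in
the Castelnuovo--de Franchis theory, cf.\ \cite{BHPV}.

\subsection{}
Section \ref{s:prel} collects the facts we need about the resolution graph and about $\Theta$.
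Section \ref{s:forms} introduces the twisted forms and their dual exponents. Section \ref{s:shape}
bounds the positive part of $Z_K-E$. In Section \ref{s:one} we exclude forms supported on a single
node. Section \ref{s:main} contains the proof of the main theorem and two examples.

\section{Preliminaries: the graph of a rational cuspidal curve}\label{s:prel}

\subsection{The embedded resolution graph}\label{ss:graph}
Throughout, $C=\{f=0\}$ is a rational cuspidal curve of degree $d$, and $U$ is of log general type,
that is, $K+E$ is big. In particular $d\geq4$. Note that $\ct(U)=1$ and $H_1(U,\Z)=\Z/d$.

Write $E=\sum_{v\in\calv}E_v$, where $E_0$ is the strict transform of $C$. The dual graph $\Gamma$ is
a tree, every $E_v$ is a smooth rational curve, and these curves form a basis of $H^2(X,\Q)$. A
\emph{cycle} is a linear combination of them. We write $\delta_v$ for the valency of $v$ and
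$e_v=E_v^2$. The determinant of a subgraph is that of its negated intersection matrix. A \emph{node}
is a vertex $v\neq0$ with $\delta_v\geq3$. Finally, define integers $N_v$ and $A_v$ by
\[
\pi^*C=\sum_v N_vE_v,\qquad K=\pi^*K_{\PP^2}+\sum_v(A_v-1)E_v .
\]
The following properties of resolutions of plane branches are standard, see \cite{EN,Wall}.
\begin{itemize}
\item[(G1)] Every node has valency $3$. The neighbours of $0$ are nodes with $e_v=-1$. All the other
vertices $v\neq0$ have $e_v\leq-2$.
\item[(G2)] For a node $w$, let $\Gamma_0,\Gamma_1,\Gamma_2$ be the components of
$\Gamma\setminus w$, with $0\in\Gamma_0$. Then $\Gamma_1$ and $\Gamma_2$ are negative definite and
have coprime determinants. The curves of $\Gamma_0\setminus0$ can be blown down to smooth points.
\item[(G3)] If $\Gamma_1$ and $\Gamma_2$ contain no node, then $A_w=\det\Gamma_1+\det\Gamma_2$.
\end{itemize}

A \emph{leg} of a node $w$ is a chain $u_1,\dots,u_k$ with $\delta_{u_1}=1$, with $\delta_{u_j}=2$
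for $j>1$, and with $u_k$ adjacent to $w$. If $C$ has only one cusp, then $\{0\}$ is a leg of a node
$w$. In that case $e_0\leq-2$. Indeed, the big divisor $K+E$ is positive on every non-zero nef class.
If $e_0\geq0$, then $E_0$ is nef and $(K+E)\cdot E_0=-1$. If $e_0=-1$, then $E_0+E_w$ is nef and
$(K+E)\cdot(E_0+E_w)=0$. Thus $e_u\leq-2$ for every vertex $u$ of every leg.

\subsection{The cycle $Z_K-E$}
Let $Z_K$ be the rational cycle numerically equivalent to $-K$. We put
\begin{equation}\label{eq:ell}
\ell:=Z_K-E=\sum_v\ell_vE_v,\qquad\text{so that}\qquad
\ell_v=\frac{3N_v}{d}-A_v,\qquad \ell\cdot E_v=2-\delta_v .
\end{equation}
Let $\calv^{>0}$ and $\calv^{<0}$ be the sets of vertices with $\ell_v>0$ and $\ell_v<0$,
respectively. Note that $\ell_0=3/d-1$ is negative and is not an integer.

\subsection{Summation along a leg}
We will twice estimate a sum of the form $\sum_vc_v(\delta_v-2+z_v)$ with $c_v,z_v\geq0$. Only the
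end-vertices can give negative terms, and the next lemma controls them.

\begin{lemma}\label{lem:leg}
Let $u_1,\dots,u_k$ be a leg of $w$ with determinant $p$. Let $c=\sum c_vE_v$ be a cycle, and let
$z_{u_j}\geq0$ be integers such that $c\cdot E_{u_j}=0$ whenever $z_{u_j}=0$. Put
$\Sigma=\sum_jc_{u_j}(\delta_{u_j}-2+z_{u_j})$.
\begin{itemize}
\item[(a)] If all the $z_{u_j}$ vanish, then $c_w=p\,c_{u_1}$ and $\Sigma=-c_w/p$. In this case we
call the leg \emph{free}.
\item[(b)] If the leg is not free and all $c_{u_j}>0$, then $\Sigma\geq0$. Equality holds only if
$z_{u_1}=1$ and $z_{u_j}=0$ for $j>1$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\Sigma=-c_{u_1}+\sum_jc_{u_j}z_{u_j}$. Put $u_{k+1}=w$. If $z_{u_j}=0$ for all $j<i$, then
the equations $c\cdot E_{u_j}=0$ give $c_{u_i}=\det(u_1,\dots,u_{i-1})\,c_{u_1}$. For $i>1$ this
determinant is at least $2$. Take $i=k+1$ for (a), and the first index with $z_{u_i}>0$ for (b).
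\end{proof}

\subsection{Deformations}
We use the following known facts.

\begin{theorem}\label{thm:known}
Let $C$ be a rational cuspidal curve such that $U$ is of log general type. Then
\begin{itemize}
\item[(a)] $U$ contains no curve isomorphic to the affine line \cite{MT};
\item[(b)] $H^0(X,\Theta)=0$ \cite{Ii,FZ1};
\item[(c)] $h^0(X,2K+E)=K\cdot(K+E)$ \cite{Pal}.
\end{itemize}
\end{theorem}

Part (c) follows from the Kawamata--Viehweg vanishing theorem, because the negative part of the
Zariski decomposition of $K+E$ has coefficients less than $1$.

Since $E\cdot(K+E)=-2$ and $c_2(\Theta)=\ct(U)=1$, the Riemann--Roch formula gives
$\chi(\Theta)=K\cdot(K+E)$, as in \cite{FZ1}. Combining this with (b), (c) and Serre duality we get
\begin{equation}\label{eq:h1}
h^1(\Theta)=h^0\big(\Omega^1_X(\log E)(K)\big)-h^0\big(\Omega^2_X(\log E)(K)\big).
\end{equation}

\section{Twisted forms and their dual exponents}\label{s:forms}

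\subsection{The cyclic cover}
Consider the normal surface $Y_0=\{t^d=f\}\subset\PP^3$, with the action of the group $\mu_d$ on $t$.
Its open part $\tU=\{t\neq0\}$ is an unramified cover of $U$. The normalization $X'$ of $X$ in $\tU$
has only cyclic quotient singularities. Let $Y$ be its minimal resolution and $\rho:Y\to X$ the
projection. The curves contracted by $\rho$ are rational. We denote by $\tE_v\subset Y$ the union of
the curves which $\rho$ maps onto $E_v$. It is smooth, and $\tE_v/\mu_d=E_v$. All the components of
$Y\setminus\tU$ other than $\tE_0$ are contracted in $Y_0$.

\begin{definition}
A \emph{twisted $p$-form} is a regular $p$-form $\theta$ on $\tU$ with $\zeta^*\theta=\zeta^3\theta$
for all $\zeta\in\mu_d$. We also regard it as a multivalued form on $U$. If $\theta\neq0$, then near a
general point of $E_v=\{x=0\}$ each branch equals $x^b\alpha$, where $b\in\Q$ and $\alpha$ is a
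section of $\Omega^p_X(\log E)$ which is not divisible by $x$. We set $\ord_v\theta=b$.
\end{definition}

The exterior derivative $\dd$ does not decrease $\ord_v$. A form of positive order is holomorphic
along $\tE_v$. A $2$-form is holomorphic along $\tE_v$ exactly when its order is positive, and it has
at most a simple pole there exactly when its order is non-negative.

Let $\Omega$ be the standard generator of $\Omega^2_{\PP^2}(3)$. The form $\omega=\Omega/t^3$ has no
zeros on $\tU$, and it vanishes to order $A_v-1-3N_v/d=-\ell_v-1$ along $E_v$ as a multivalued section
of $\calO_X(K)$. The map $\theta\mapsto\omega\otimes\theta$ identifies the twisted $p$-forms with the
regular sections of $\Omega^p_U(K)$. Therefore
\begin{equation}\label{eq:cong}
\ord_v\theta\equiv\ell_v\pmod\Z,
\end{equation}
and $H^0(\Omega^p_X(\log E)(K))$ is identified with
\[
\calA^p:=\{\text{twisted $p$-forms }\theta\ :\ \ord_v\theta\geq\ell_v+1\ \text{ for all }v\}.
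\]
Let $W\subset\calA^1$ be the subspace of closed forms. Then \eqref{eq:h1} becomes
\begin{equation}\label{eq:index}
h^1(\Theta)=\dim W-\dim\big(\calA^2/\dd\calA^1\big).
\end{equation}
We will also need the space $V$ of twisted $1$-forms which are holomorphic on the whole of $Y$.

\subsection{The dual exponent of a closed form}\label{ss:dual}
Fix $0\neq\theta\in W$ and put $b_v=\ord_v\theta$. By analogy with \cite{L} we call
\[
\cell:=\sum_vb_vE_v
\]
the \emph{dual exponent} of $\theta$. The cycle $\cell-Z_K$ is integral and effective. The divisorial
part of the zero scheme of $\omega\otimes\theta$ is $\cell-Z_K+G$, where $G$ is effective and has no
component in $E$. Hence $\theta$ defines a map
\begin{equation}\label{eq:B}
\calO_X(B)\longrightarrow\Omega^1_X(\log E)
\end{equation}
with finitely many zeros, where $B$ is an integral divisor numerically equivalent to $\cell+G$. We set
$z_v:=-B\cdot E_v\in\Z$.

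\begin{lemma}\label{lem:dual}\
\begin{itemize}
\item[(a)] If $b_v\neq0$, then $z_v\geq0$ and $\cell\cdot E_v\leq0$.
\item[(b)] We have $\cell\geq0$ and $\theta\in V$.
\item[(c)] Let $b_v>0$. At any point of $E_v$ choose coordinates with $E_v=\{x=0\}$ and
$E\subset\{xy=0\}$. Put $b'=b_u$ if $\{y=0\}=E_u$, and $b'=0$ if the point is smooth on $E$. Then
$\theta=\dd(x^{b_v}y^{b'}h)$ with $h$ holomorphic. If $z_v=0$, then $h$ is a unit at every point of
$E_v$, and $\cell\cdot E_v=0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) At a general point of $E_v$ write $\theta=x^{b_v}(r\,\dd x/x+s\,\dd y)$. Since $\theta$ is closed,
$\partial_yr=b_vs$ on $E_v$. The functions $r$ and $s$ do not both vanish identically on $E_v$, so $r$
does not. Thus the composition of \eqref{eq:B} with the residue along $E_v$ is a non-zero map
$\calO_X(B)|_{E_v}\to\calO_{E_v}$, and $z_v$ is the number of its zeros. Moreover,
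$\cell\cdot E_v=-z_v-G\cdot E_v\leq0$.

(b) Divide $\cell$ according to signs as $\cell_+-\cell_-$, where the two cycles are effective and have
no common component. Since $b_0\geq3/d$, the cycle $\cell_-$ is $\pi$-exceptional. By (a) we have
$0\geq\cell\cdot\cell_-\geq-\cell_-^{\,2}$, and hence $\cell_-=0$.

It follows that $\theta$ has at most logarithmic poles on $Y$, and no pole along $\tE_0$. The residues
of a logarithmic $1$-form give a linear relation in $H^2(Y,\C)$ between its polar curves. These curves
are contracted in $Y_0$, so they are linearly independent. Hence there are no poles.

(c) Write $\theta=x^{b_v}y^{b'}(r\,\dd x/x+s\,\dd y/y)$ with $r=\sum r_{ij}x^iy^j$. Put
$h=\sum r_{ij}x^iy^j/(b_v+i)$ and $\phi=x^{b_v}y^{b'}h$. The form $\theta-\dd\phi$ is closed, has no
$\dd x$ term and is divisible by $x^{b_v}$. So it is zero.

Let $g$ be a local equation of $G$. The function $\phi$ is constant on every branch of $G$ through our
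point, so it vanishes there. If such a branch has multiplicity $k$ in the divisor of $h$, then it has
multiplicity $k-1$ in $G$. Hence $h/g$ is holomorphic and has the same zero set as $h$. The residue map
of (a) is given locally by $b_v(h/g)|_{E_v}$. If $z_v=0$, it has no zeros. Then $h$ is a unit, $G$ does
not meet $E_v$, and $\cell\cdot E_v=0$.
\end{proof}

\subsection{The support of a holomorphic form}\label{ss:supp}
For $0\neq\theta\in V$ we define the \emph{support}
\[
R(\theta):=\{v\in\calv\ :\ \theta|_{\tE_v}\neq0\}=\{v\in\calv\ :\ \ord_v\theta=0\}.
\]
By \eqref{eq:cong}, $\ell_v$ is an integer for $v\in R(\theta)$. If $\theta\in W$, then
$0\geq\ell_v+1$, so
\begin{equation}\label{eq:neg}
R(\theta)\subset\{v\ :\ \ell_v\leq-1\}\subset\calv^{<0}\qquad(0\neq\theta\in W).
\end{equation}
Let $V_v$ be the space of holomorphic $1$-forms on $\tE_v$ on which $\zeta\in\mu_d$ acts by $\zeta^3$.

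For $\theta_1,\theta_2\in V$, the class of $\sqrt{-1}\,\theta_1\wedge\bar\theta_2$ on $Y$ is invariant,
and it is orthogonal to the rational curves contracted by $Y\to X'$. Since
$H^2(X',\C)^{\mu_d}=H^2(X,\C)$, it is the pullback of a unique class
$\langle\theta_1,\theta_2\rangle\in H^2(X,\C)$. Computing with the forms themselves gives
\begin{equation}\label{eq:prod}
\langle\theta_1,\theta_2\rangle^2=0,\qquad
\langle\theta_1,\theta_2\rangle\cdot\langle\theta_2,\theta_1\rangle
=-\langle\theta_1,\theta_1\rangle\cdot\langle\theta_2,\theta_2\rangle .
\end{equation}

\begin{lemma}\label{lem:supp}
Let $\theta,\theta_1,\theta_2$ be non-zero elements of $V$.
\begin{itemize}
\item[(a)] Every $v\in R(\theta)$ is a node, $\dim V_v=1$, and $\ell_u\notin\Z$ for the neighbours $u$
of $v$.
\item[(b)] $\langle\theta_1,\theta_2\rangle\cdot E_v\neq0$ if and only if
$v\in R(\theta_1)\cap R(\theta_2)$.
\item[(c)] $R(\theta)\neq\emptyset$, and $d\geq6$.
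\end{itemize}
\end{lemma}

\begin{proof}
(a) We have $v\neq0$ because $\ell_0\notin\Z$, so $\delta_v\leq3$. A non-zero element of $V_v$ is a
multivalued form on $E_v\cong\PP^1$. Near each point it is a unit times $y^{\alpha}\dd y/y$, with
$\alpha>0$. At $E_v\cap E_u$ we have $\alpha\equiv\ell_u$ modulo $\Z$, and at all the other points
$\alpha$ is an integer. The sum of the numbers $1-\alpha$ over all points is $2$. This forces
$\delta_v=3$, with $\alpha<1$ at the three special points and $\alpha=1$ elsewhere. In particular no
non-zero element of $V_v$ vanishes at a general point, so $\dim V_v=1$.

(b) The intersection number is a non-zero multiple of $\int_{\tE_v}\theta_1\wedge\bar\theta_2$. Now
apply (a).

(c) The class $\langle\theta,\theta\rangle$ has positive product with a K\"ahler class of $X$. Since the
$E_v$ form a basis, (b) gives a vertex $w\in R(\theta)$. Let $\Gamma_1,\Gamma_2$ be as in (G2). By
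\eqref{eq:ell} and $\ell_w\in\Z$, the coefficients of $\ell$ on $\Gamma_j$ lie both in
$\frac1{\det\Gamma_j}\Z$ and in $\frac1d\Z$. By (a) they are not all integers. So $d$ has a prime factor
in common with each of two coprime numbers.
\end{proof}

\section{The shape of the cycle $Z_K-E$}\label{s:shape}

In this section we fix $0\neq\theta\in W$ and keep the notation of \ref{ss:dual}. Thus $b_v=0$ for
$v\in R(\theta)$, while $b_v>0$ and $z_v\geq0$ for all the other vertices.

\subsection{A counting inequality}
The equality $\ct(U)=1$ bounds the dual exponent as follows.

\begin{prop}\label{prop:count}
$\displaystyle\sum_{v\in\calv}b_v(\delta_v-2+z_v)\leq1$.
\end{prop}

\begin{proof}
Put $\Lambda=K+E-B$. The map \eqref{eq:B} is a section of $\Omega^1_X(\log E)(-B)$ with finitely many
zeros. Hence the second Chern number $1-B\cdot\Lambda$ of this bundle is non-negative. Since
\[
B\cdot\Lambda=\sum_vb_v(\delta_v-2+z_v)+G\cdot\Lambda,
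\]
it is enough to show that $G'\cdot\Lambda\geq0$ for every component $G'$ of $G$.

We have $\Omega^1_X(\log E)(-B)\cong\Theta(\Lambda)$, so the section is a vector field $\xi$ with values
in $\calO_X(\Lambda)$, annihilated by $\theta$. At a general point of $G'$ we can write
$\theta=\dd(g^k)$, where $g$ is a reduced equation of $G'$. So $\xi$ is tangent to $G'$ and non-zero
there. It induces a non-zero meromorphic vector field, with values in $\calO(\Lambda)$, on the
normalization of $G'$.

This field is holomorphic over the smooth points of $G'\cap U$. We claim that it vanishes at each of the
$n$ remaining points of the normalization. At such a point it suffices to find a non-zero function $x$,
vanishing at the point, for which $\xi(x)/x$ is holomorphic on the normalization. Over $E$ take a local
equation of $E$. Over a singular point of $G'\cap U$ the field $\xi$ vanishes, so a coordinate of minimal
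order on the branch will do.

Therefore $G'\cdot\Lambda\geq2\gamma-2+n$, where $\gamma$ is the genus of the normalization. As $U$ is
affine, $G'$ meets $E$. So this bound is negative only if $G'\cap U$ is an affine line, which is excluded
by Theorem \ref{thm:known}(a).
\end{proof}

\subsection{The positive part}

\begin{theorem}\label{thm:shape}
If $W\neq0$, then $\calv^{>0}$ contains at most one node, and $\ell_v\leq1$ for all $v\in\calv$.
\end{theorem}

\begin{proof}
For a node $w$, let $\Sigma_w$ be the part of the sum in Proposition \ref{prop:count} which comes from
$w$ and its legs. All the remaining terms are non-negative. By Lemma \ref{lem:dual}(c) we may apply Lemma
\ref{lem:leg} to $c=\cell$, and we get
\begin{equation}\label{eq:node}
\Sigma_w\ \geq\ b_w\Big(1-\sum_{T\text{ a free leg of }w}\frac1{\det T}\Big).
\end{equation}
The right hand side is non-negative if $w$ has at most two legs. If $w$ has three legs, it is the only
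node, so $b_w=0$ by Lemma \ref{lem:supp}. Hence $\Sigma_w\geq0$ for every node, and
$\sum_w\Sigma_w\leq1$.

Now let $w$ be a node with $\ell_w>0$. Then $\{0\}$ is not a leg of $w$. Indeed, otherwise
\eqref{eq:ell}, together with $e_0\leq-2$ and $d\geq6$, would give $\ell_w=1+e_0(1-3/d)\leq0$.

If $w$ has at most one free leg, then \eqref{eq:node} gives $\Sigma_w\geq b_w/2\geq(\ell_w+1)/2$.

Otherwise $w$ has two free legs, with coprime determinants $p,q\geq2$, and $A_w=p+q$ by (G3). The cycle
$c=\cell-\frac3d\pi^*C$ is integral by \eqref{eq:cong}, and it is orthogonal to the curves of both legs.
By Lemma \ref{lem:leg}(a), $c_w$ is divisible by $pq$. On the other hand,
\[
c_w=b_w-\ell_w-A_w\geq1-p-q>-pq .
\]
So $c_w\geq0$, that is, $b_w\geq\ell_w+p+q\geq\ell_w+5$. Now \eqref{eq:node} gives
$\Sigma_w\geq(\ell_w+5)/6$.

In both cases $\Sigma_w>1/2$, and $\Sigma_w\leq1$ implies $\ell_w\leq1$. This proves the theorem for
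nodes.

It remains to see that a positive maximum of $v\mapsto\ell_v$ is attained at a node. Suppose it is
attained at a vertex $v$ which is not a node. Then $v\neq0$, so $\delta_v\leq2$ and $e_v\leq-2$. By
\eqref{eq:ell}, the sum of the $\ell_u$ over the neighbours $u$ of $v$ is at least $2\ell_v$. Hence
$\delta_v=2$, and both neighbours attain the maximum. Moving along the chain we reach a node.
\end{proof}

\begin{corollary}\label{cor:forms}
Assume that $W\neq0$. Let $\sigma$ be a twisted $2$-form such that $\ord_v\sigma\geq0$ if $\ell_v\leq-1$,
and $\ord_v\sigma>0$ otherwise. Then $\sigma\in\calA^2$.
\end{corollary}

\begin{proof}
The number $\ord_v\sigma-\ell_v$ is an integer. It is positive if $\ell_v\leq0$, and by Theorem
\ref{thm:shape} it is non-negative if $\ell_v>0$. So $\omega\otimes\sigma$ is a section of
$\calO_X(2K+E+P)$, where $P=\sum_{v\in\calv^{>0}}E_v$. We have to show that it vanishes on $P$.

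The restriction of this line bundle to $P$ is $\omega_P(K+E)$, where $\omega_P$ is the dualizing sheaf.
The curve $P$ is a disjoint union of trees of rational curves, so line bundles on it are determined by
their degrees. The degrees $(K+E)\cdot E_v=\delta_v-2$ are non-positive on $P$, with at most one
exception, where the degree is $1$. Hence $\omega_P(K+E)$ embeds in $\omega_P(x)$ for a smooth point
$x\in P$. By the residue theorem, $H^0(\omega_P(x))=H^0(\omega_P)=0$.
\end{proof}

\section{Forms supported on a single node}\label{s:one}

\subsection{}
This section is devoted to the proof of the following statement.

\begin{prop}\label{prop:one}
The support of every non-zero $\theta\in W$ contains at least two nodes.
\end{prop}

Suppose on the contrary that $R(\theta)=\{w\}$. Let $\Gamma_0,\Gamma_1,\Gamma_2$ be as in (G2), and
write $E_{\Gamma_j}$ for the corresponding curves. We will construct a fibration of $X$, show that it is
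elliptic, and find that its singular fibres cannot exist.

\subsection{The fibration}
The real class $M=\langle\theta,\theta\rangle$ satisfies $M^2=0$, $M\cdot E_w\neq0$, and $M\cdot E_v=0$
for $v\neq w$. Write it as a cycle. These relations show that its $E_w$-coefficient is zero. Then its
coefficients on the negative definite graphs $\Gamma_1$ and $\Gamma_2$ vanish too.

Divide $M$ according to signs as $M_+-M_-$. From $M\cdot M_+=0$ we get $M_+^2\geq0$, so $M_+$ is
proportional to $M$ by the Hodge index theorem. Thus $M$ or $-M$ is effective. Since $\Gamma_0$ is
connected, the support of $M$ is the whole of $\Gamma_0$.

We have $M\cdot\cell=0$ because $b_w=0$. By Lemma \ref{lem:dual}(a) this forces $\cell\cdot E_v=0$, and
hence $z_v=0$, for all $v\in\Gamma_0$. Consider the local primitives of Lemma \ref{lem:dual}(c) along
$E_{\Gamma_0}$. They are unique up to $d$-th roots of unity. So their $d$-th powers glue to a holomorphic
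function on a neighbourhood of $E_{\Gamma_0}$, whose zero set is exactly $E_{\Gamma_0}$.

This function is proper on a smaller neighbourhood. Its zero divisor and a nearby level curve are
disjoint and homologous, hence linearly equivalent on the rational surface $X$. The Stein factorization
of the pencil they span is a morphism with connected fibres
\[
\psi:X\to\PP^1,\qquad\psi^{-1}(\infty)=E_{\Gamma_0}.
\]
Write $F_c=\psi^*(c)$, and $F$ for a general fibre. The only component of $E$ which does not lie in a
fibre is $E_w$.

For $c\in\C$ the fibre $F_c$ is not contained in $E$, since $\Gamma_1$ and $\Gamma_2$ are negative
definite. Let $n_c$ be the number of components of $F_c$. The Picard number $|\calv|$ is at least
$2+\sum_{c\in\PP^1}(n_c-1)$, and $|\calv|-1$ components of $E$ lie in fibres. It follows that for
$c\in\C$ the fibre $F_c$ has exactly one component $D_c$ outside $E$. Let $k_c$ be its multiplicity.

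The form $\theta$ vanishes on the fibres near $\infty$, hence on the general fibre. So it is the pullback
of a holomorphic form on the curve $S$ in the Stein factorization $Y\to S\to\PP^1$ of $\psi\circ\rho$.
Thus $S\to\PP^1$ is a cyclic cover of positive genus, and it has at least two branch points
$c_1,c_2\in\C$. Put $D_i=D_{c_i}$ and $k_i=k_{c_i}$. As $\tU\to U$ is unramified, $k_i$ is divisible by
the ramification index at $c_i$, so $k_i\geq2$.

The numbers $k_1$ and $k_2$ are coprime. Indeed, for a common divisor $k$, the $k$-th roots of
$\psi-c_1$ and $\psi-c_2$ define a connected unramified $(\Z/k)^2$-cover of $U$, while $H_1(U,\Z)$ is
cyclic. In particular we may assume that $k_2\geq3$.

\subsection{The curve $E_w$ is a section}
Put $\kappa=F\cdot E_w$. The restriction of $\psi$ to $E_w$ has a single pole, so it is a polynomial of
degree $\kappa$. Hence $c_1$ and $c_2$ together have at least $\kappa+1$ preimages on $E_w$.

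Let $s_i$ be the number of the curves $E_{\Gamma_1},E_{\Gamma_2}$ which lie over $c_i$. They account for
$s_i$ preimages of $c_i$, and every other preimage has multiplicity at least $k_i$. Therefore
\[
\kappa+1\ \leq\ \sum_{i=1}^2\Big(s_i+\frac{\kappa-s_i}{k_i}\Big)
\ \leq\ \kappa+\frac{s_1+s_2}{2}\ \leq\ \kappa+1 .
\]
So $s_1+s_2=2$ and, as $k_2\geq3$, also $\kappa=s_2$.

Suppose that $\kappa=s_2=2$. Then for $j=1,2$ the neighbour of $w$ in $\Gamma_j$ has multiplicity $1$ in
$F_{c_2}$. But the equations $F_{c_2}\cdot E_v=0$ show that the multiplicities on $\Gamma_j$ lie in
$\frac{k_2}{\det\Gamma_j}\Z$. So $k_2$ divides both determinants, contrary to (G2). Hence
$\kappa=s_1=s_2=1$, and after renumbering the graphs we have
\[
F_{c_i}=k_iD_i+\sum_{v\in\Gamma_i}m_vE_v\qquad(i=1,2).
\]
Here the neighbour of $w$ has $m_v=1$, and $D_i$ does not meet $E_w$. All the other fibres over $\C$ are
reduced and irreducible.

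\subsection{The fibration is elliptic}
Put $n=(K+E)\cdot F=-\ct(F\cap U)$. Then $n=-\ell_w$, so $n\geq1$ by \eqref{eq:neg}. For $i=1,2$ we have
\begin{equation}\label{eq:fibre}
n=(K+E+D_i)\cdot F_{c_i}
=k_i\,(K+E+D_i)\cdot D_i+\sum_{v\in\Gamma_i}m_v(\delta_v-2+D_i\cdot E_v).
\end{equation}

We claim that the last sum is positive. Apply Lemma \ref{lem:leg} to the cycle
$\sum_{v\in\Gamma_i}m_vE_v$ and the integers $D_i\cdot E_v$. Suppose first that $\Gamma_i$ contains nodes.
By (G2), each of them has at most two legs, and two legs have coprime determinants. So a node $u$ together
with its legs contributes at least $m_u/6$, and the other terms are non-negative.

If $\Gamma_i$ contains no node, it is a leg of $w$. It is not free, because the fibre is connected. So the
sum is non-negative, and it vanishes only if $D_i\cdot E=1$ and $D_i$ meets the end-vertex $u_1$. In that
case $F_{c_i}\cdot D_i=0$ shows that $k_i$ divides $m_{u_1}$. The equations $F_{c_i}\cdot E_{u_j}=0$ then
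show that $k_i$ divides all the $m_{u_j}$. This is absurd, since the last of them is $1$. The claim
follows.

By adjunction, $(K+E+D_i)\cdot D_i\geq-\ct(D_i\cap U)$. So \eqref{eq:fibre} gives
$\ct(D_i\cap U)\geq-(n-1)/k_i$. For the other $c\in\C$ we have $\ct(D_c\cap U)\geq-n$, with equality only
if $F_c$ is smooth. Therefore
\[
1=\ct(U)=-n+\sum_{c\in\C}\big(\ct(D_c\cap U)+n\big)
\ \geq\ 1+(n-1)\Big(1-\frac1{k_1}-\frac1{k_2}\Big).
\]
Since $1/k_1+1/k_2<1$, we get $n=1$, and all these estimates are equalities. So $F$ has genus one,
$\ct(D_i\cap U)=0$ for $i=1,2$, and the only singular fibres lie over $c_1$, $c_2$ and $\infty$.

\subsection{End of the proof of Proposition \ref{prop:one}}
We use Kodaira's classification, see \cite[Chapter V]{BHPV}. The Euler characteristic of $F_{c_i}$ equals
that of $E_{\Gamma_i}$, which is the number of components of $F_{c_i}$. So $F_{c_i}$ has first Betti number
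$1$. On the relatively minimal model it has type $I_{r_i}$ with $r_i\geq1$. By (G2), the fibre $F_\infty$
blows down to an irreducible rational curve with only locally irreducible singularities. So it has type
$II$. Since the surface is rational, $r_1+r_2+2=12$.

The monodromies at $c_1$ and $c_2$ are the $r_1$-th and $r_2$-th powers of two transvections. If their
vanishing cycles have intersection number $j$, then the product has trace $2-r_1r_2j^2$. This product is
inverse to the monodromy of a fibre of type $II$, which has trace $1$. Hence $r_1=r_2=1$, a contradiction.
\qed

\section{Counting residues and the rigidity theorem}\label{s:main}

\subsection{The size of the supports}
Let $\calR$ be the union of the supports of all non-zero elements of $W$.

\begin{prop}\label{prop:size}
If $W\neq0$, then $|\calR|\geq\dim W+\dim V$.
\end{prop}

\begin{proof}
Suppose not. Then there are subsets $I_1,I_2\subset\calR$, with $|I_1|<\dim W$ and $|I_2|<\dim V$, whose
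union misses at most one element of $\calR$. By Lemma \ref{lem:supp}(a), vanishing on $\tE_v$ is one linear
condition for each $v\in\calR$. So we can choose non-zero forms $\theta_1\in W$ and $\theta_2\in V$ with
$R(\theta_i)\cap I_i=\emptyset$. Then $R(\theta_1)\cap R(\theta_2)$ has at most one element.

By Lemma \ref{lem:supp}(b), the class $\langle\theta_1,\theta_2\rangle$ is orthogonal to all the $E_v$ with
at most one exception. So it is a complex multiple of a real class. Its square is zero, hence so is its
product with its conjugate $\langle\theta_2,\theta_1\rangle$. By \eqref{eq:prod}, the non-zero real classes
$\langle\theta_1,\theta_1\rangle$ and $\langle\theta_2,\theta_2\rangle$ are therefore isotropic and
orthogonal. By the Hodge index theorem they are proportional. Thus $R(\theta_1)=R(\theta_2)$, and this set
has at most one element. This contradicts Proposition \ref{prop:one}.
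\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $C\subset\PP^2$ be a rational cuspidal curve whose complement is of log general type, and let $(X,E)$ be
its minimal embedded resolution. Then
\[
H^1\big(X,T_X(-\log E)\big)=0.
\]
In particular, every rational cuspidal curve with at least three cusps is projectively rigid.
\end{theorem}

\begin{proof}
By \eqref{eq:index} we have to show that $\dim(\calA^2/\dd\calA^1)\geq\dim W$. We may assume that $W\neq0$.
By Lemma \ref{lem:supp}(a), no two vertices of $\calR$ are adjacent. So $T=\bigcup_{v\in\calR}\tE_v$ is a
smooth curve on $Y$. Consider the residue sequence
\[
H^0(Y,K_Y+T)\longrightarrow H^0(T,\Omega^1_T)\longrightarrow H^1(Y,K_Y).
\]
The second map is dual to the restriction $H^1(\calO_Y)\to H^1(\calO_T)$. Hence a form $r$ on $T$ is a
residue if and only if $\int_Tr\wedge\bar\theta=0$ for every holomorphic $1$-form $\theta$ on $Y$. For
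$r\in\bigoplus_{v\in\calR}V_v$ only the forms $\theta\in V$ impose a condition, because different
eigenspaces of $\mu_d$ are orthogonal.

Let $Q$ be the space of twisted $2$-forms in $H^0(Y,K_Y+T)$. The sequence is equivariant, so the residue map
on $Q$ has rank at least $|\calR|-\dim V$. By Proposition \ref{prop:size}, this rank is at least $\dim W$.

An element of $Q$ has non-negative order at the vertices of $\calR$, and positive order at all the others.
By \eqref{eq:neg} and Corollary \ref{cor:forms}, we get $Q\subset\calA^2$.

Finally, let $\sigma\in Q\cap\dd\calA^1$. Then $\sigma$ is exact on $\tU$. Every class in $H_1(T,\Z)$ is
represented by loops which avoid the other components of $Y\setminus\tU$. The integrals of $\sigma$ over the
tubes around these loops vanish. So the residue of $\sigma$ is a holomorphic form without periods, and it is
zero. Hence the image of $Q$ in $\calA^2/\dd\calA^1$ has dimension at least $\dim W$, as required.

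The last assertion follows from \cite{Wak}.
\end{proof}

\begin{corollary}\label{cor:main}\
\begin{itemize}
\item[(a)] For each $d$ there are only finitely many projective equivalence classes of rational cuspidal
curves of degree $d$ whose complement is of log general type.
\item[(b)] For every such curve, $h^2(X,\Theta)=K\cdot(K+E)$. Thus $C$ is unobstructed if and only if
$K\cdot(K+E)=0$, a condition which depends only on the topological types of the cusps.
\end{itemize}
\end{corollary}

\begin{proof}
(a) The rational cuspidal curves of degree $d$ form a constructible set. Divide it into finitely many smooth
irreducible strata, over each of which the minimal embedded resolutions locally form a family. Let $C$ be a
curve whose complement is of log general type. By Theorem \ref{thm:main}, the family of pairs $(X,E)$ is
trivial near $C$. The trivialization respects the components of $E$, so it descends to $\PP^2$. Hence the
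orbit of $C$ under $PGL_3(\C)$ contains a neighbourhood of $C$ in its stratum. Being constructible, it
contains a Zariski open subset of the stratum. So each stratum meets at most one such orbit.

(b) We have $h^0(\Theta)=h^1(\Theta)=0$ and $\chi(\Theta)=K\cdot(K+E)$. The cusps determine $d$ by the genus
formula, and hence they determine the weighted graph $\Gamma$.
\end{proof}

\subsection{Examples}

\begin{example}
The tricuspidal curves of degree $d$ found in \cite{FZ2} have a cusp of topological type $x^{d-2}=y^{d-1}$.
At its node $w$ we have $N_w=(d-1)(d-2)$ and $A_w=2d-3$, so $\ell_w=d-6+6/d$. For $d\geq7$ this exceeds $1$.
Hence $W=0$ by Theorem \ref{thm:shape}, and the known rigidity of these curves follows from
\eqref{eq:index} and this single coefficient of $Z_K-E$.
\end{example}

\begin{example}
Outside log general type, a holomorphic twisted form can be supported on a single node. One of Kashiwara's
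pencils \cite{Ka} contains a rational curve $\{g^2+h^5=0\}$ of degree $10$, where $\deg g=5$ and $\deg h=2$.
Its only singular point has topological type $x^4=y^{25}$. The functions $u=g/t^5$ and $v=h/t^2$ map $Y$ onto
the genus two curve $u^2+v^5=1$. The pullback of $\dd v/u$ is a non-zero element of $V$, supported on the
unique node $w$. Here $\ell_w=30-29=1$, so $w$ lies in $\calv^{>0}$ and the form does not belong to $W$.
Accordingly, the pencil has $(K+E)\cdot F=-\ell_w=-1$, and $U$ is fibred by affine lines.
\end{example}

\end{document}
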